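\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\Bimod}{\operatorname{Bimod}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\B}{\operatorname{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
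\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ot}{\otimes}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\begin{center}
{\LARGE\bf Factors of type II$_1$ with a prescribed \vspace{2mm} \\ category of finite index bimodules}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We prove that every rigid C$^*$-tensor category is the category of all finite index bimodules of a II$_1$ factor $M$. One can choose $M$ with property (T) exactly when the category has countably many irreducible objects. We also prescribe the left and right dimensions of the bimodules and determine all embeddings of $M$ into its amplifications. In particular, there are property (T) factors without non-trivial finite index subfactors, and every countable subgroup of $\R^*_+$ is the fundamental group of a property (T) factor.
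\end{abstract}

\section*{Introduction}

The bimodules over a II$_1$ factor $M$ that have finite dimension on both sides form a rigid C$^*$-tensor category $\Bimod(M)$. Together with these dimensions, it determines the outer automorphism group, the fundamental group and the finite index subfactors of $M$. Using the work of Ioana, Peterson and Popa \cite{IPP}, Vaes proved in \cite{V1} that $\Bimod(M)$ can be trivial. We prove that $\Bimod(M)$ can be \emph{any} rigid C$^*$-tensor category, and that for factors with \emph{property (T)}, countability is the only restriction.

Several classes of categories have been realized since \cite{V1}. Explicit computations of $\Bimod(M)$ were given in \cite{V2,DV}. Falgui\`eres and Vaes \cite{FV} obtained the representation categories of second countable compact groups. Falgui\`eres and Raum \cite{FR} obtained all unitary fusion categories, as well as some categories with uncountably many irreducible objects. Bimodules that are finite on one side only were computed for certain factors in \cite{De,PV}, including factors for which all of them are trivial. A general category was known to be a \emph{full subcategory} of some $\Bimod(M)$, see \cite{Ya,BHP,GY}. Our task is to remove all other bimodules.

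Less is known for property (T) factors. Connes \cite{Co} showed that their outer automorphism groups and fundamental groups are countable. Chifan, Ioana, Osin and Sun \cite{CIOS} realized every countable group as the outer automorphism group of such a factor. Chifan and Lim \cite{CL} found examples whose finite index subfactors all have integer index. The first examples with trivial fundamental group are in \cite{CDHK}, and the first with non-trivial fundamental group were recently found by Suzuki \cite{Su}. He asks whether the fundamental group of a property (T) factor can be infinitely generated and whether it can contain an irrational number. Corollary \ref{cor} answers both questions positively.

The proof starts from a factor $N$ on which the category $\cC$ acts. We attach copies of one fixed factor $Q$ to it by $\cC$-equivariant amalgamated free products, in the spirit of Popa's construction of subfactors \cite{P95,PS}. As in \cite{IPP,V1}, property (T) subalgebras can be located in such free products. We choose $Q$ so that the attached copies are its only embeddings, and the pattern in which they overlap then determines every bimodule. To obtain property (T), we let a simple Kazhdan group $\Lambda$ act on the construction in such a way that the products of three translates of one unitary are dense in the unitary group, and we take the crossed product. Deducing property (T) from bounded generation is an idea of Shalom \cite{Sh}.

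\section*{Notations, terminology and preliminaries}

Von Neumann algebras carry a faithful normal trace, which is a state unless the algebra is said to be semifinite. Inclusions preserve the trace. We write $P^n = \mathrm{M}_n(\C) \ot P$, and $P^t$ for the amplifications of a II$_1$ factor. Property (T) is meant in the sense of \cite{CJ}.

A $D$-$P$-bimodule $X$ is \emph{right-finite} if $\dim(X_P) < \infty$, and \emph{bifinite} if also $\dim({}_D X) < \infty$. A normal unital $^*$-homomorphism $\theta : D \to pP^np$ defines the right-finite bimodule $H(\theta) = p(\C^n \ot L^2(P))$. If $P$ is a II$_1$ factor, all right-finite bimodules are of this form. We denote by $\Hom(X,Y)$ the bounded bimodular maps and call $X,Y$ \emph{disjoint} if this space is zero. For $P \subset P_1$, we abbreviate $X \ot_P L^2(P_1)$ to $X \ot_P P_1$.

We say that $D$ \emph{stably embeds} into $P$ if there is a non-zero right-finite $D$-$P$-bimodule. A II$_1$ factor with property (T) does not stably embed into an algebra with the Haagerup property \cite{CJ}.

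A $D$-$P$-bimodule is \emph{weakly mixing} if it has no non-zero right-finite subbimodule. It is \emph{coarse} if it is contained in a multiple of $L^2(D) \ot L^2(P)$. An inclusion $P \subset P_1$ is \emph{coarse} if $L^2(P_1) \ominus L^2(P)$ is a coarse $P$-$P$-bimodule. Malnormal subgroups give coarse inclusions of group von Neumann algebras. We use the following standard facts.

\begin{itemize}
\item[(F1)] Coarseness is preserved by direct sums, by restriction to subalgebras and by tensoring with arbitrary bimodules. If $D$ is diffuse, coarse $D$-$P$-bimodules are weakly mixing.
\item[(F2)] Weak mixing is preserved by direct sums. If $Y$ is a weakly mixing $D$-$A$-bimodule and $W$ is any $A$-$D$-bimodule, then $Y \ot_A W$ has no non-zero $D$-central vector.
\item[(F3)] For right-finite $D$-$P$-bimodules $X,Y$, the bimodule $Y \ot_P \overline{X}$ is the $L^2$-completion of the right $P$-linear operators $X \to Y$, and $\Hom(X,Y)$ is dense in its space of $D$-central vectors. This has two consequences for $P \subset P_1$. If $X \neq 0$ is contained in a right-finite $D$-$P_1$-bimodule $X_1$, then $\Hom(X \ot_P P_1,X_1) \neq 0$. If $P \subset P_1$ is coarse and $D$ is diffuse, then
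$$\Hom(X \ot_P P_1, Y \ot_P P_1) = \Hom(X,Y) \ot 1 \; .$$
\end{itemize}

\section*{The bimodule category of a II$_1$ factor}

Rigid C$^*$-tensor categories are essentially small, have an irreducible unit, and are closed under subobjects and finite direct sums. Given such a category $\cC$, we denote by $I$ a set of representatives of its irreducible objects, by $1 \in I$ the unit and by $d(i)$ the intrinsic dimension. A \emph{modulus} on $\cC$ is a map $\chi : I \to \R^*_+$ with $\chi(k) = \chi(i)\chi(j)$ whenever $k$ is contained in $i \ot j$. The constant map $1$ is an example.

Every fully faithful unitary tensor functor $\cC \to \Bimod(M) : i \mapsto H_i$ has a modulus, defined by
$$\dim((H_i)_M) = \chi(i) d(i) \quad\text{and}\quad \dim({}_M H_i) = \chi(i)^{-1} d(i) \; .$$
Indeed, all three dimensions are additive and multiplicative, so that the condition on $\chi$ follows from the equality case of the Cauchy-Schwarz inequality.

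By \cite{BHP} for countable $I$ and \cite{GY} in general, $\cC$ admits a fully faithful unitary tensor functor $i \mapsto H^0_i$ into $\Bimod(L\F)$, for a free group $\F$ that is countable if $I$ is. Let $\chi_0$ be its modulus, and let $\chi$ be any modulus. A trace scaling flow on the hyperfinite II$_\infty$ factor gives invertible bimodules $K_t$ of right dimension $t$ over the hyperfinite II$_1$ factor, with associative isomorphisms $K_s \ot K_t \cong K_{st}$. Passing to $H^0_i \ot K_{\chi(i)/\chi_0(i)}$, we get our starting point.

\begin{itemize}
\item[(F4)] For every $\cC$ and $\chi$, there is a II$_1$ factor $N$ with the Haagerup property, separable if $I$ is countable, and a fully faithful unitary tensor functor $\cC \to \Bimod(N)$ with modulus $\chi$.
\end{itemize}

\section{Statement of the main results}

\begin{theorem} \label{thm.all}
Let $\cC$ be a rigid C$^*$-tensor category and $\chi$ a modulus on $\cC$. There exist a II$_1$ factor $M$ and a unitary tensor equivalence $\cC \to \Bimod(M) : i \mapsto H_i$ with modulus $\chi$, such that every right-finite $M$-$M$-bimodule is a direct sum of copies of the $H_i$, $i \in I$.
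\end{theorem}

\begin{theorem} \label{thm.T}
The factor in Theorem \ref{thm.all} can be chosen with property (T), and hence separable, if and only if $I$ is countable.
\end{theorem}

The existence theorem of \cite{V1} corresponds to the trivial category.

\begin{corollary} \label{cor}
\begin{enumerate}
\item There is a property (T) II$_1$ factor $M$ all of whose right-finite bimodules are multiples of $L^2(M)$. In particular, every finite index subfactor $M_0 \subset M$ is of the form $1 \ot M_0 \subset \mathrm{M}_n(\C) \ot M_0$.
\item Let $G$ be a countable group and $\chi : G \to \R^*_+$ a homomorphism. There is a property (T) II$_1$ factor $M$ with $\Out(M) \cong \ker \chi$ and fundamental group $\chi(G)$. So the fundamental groups of property (T) factors are exactly the countable subgroups of $\R^*_+$.
\item Every number in $\{4\cos^2(\pi/n) \mid n \geq 3\} \cup [4,\infty)$ is the index of an irreducible subfactor of a property (T) II$_1$ factor.
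\end{enumerate}
\end{corollary}

{\bf Organization of the proofs.} Section \ref{sec.IPP} deals with iterated amalgamated free products. The building block $Q$ is constructed in Section \ref{sec.block}, and Section \ref{sec.ext} explains how to attach it equivariantly. The results above are proved in Section \ref{sec.proof}. The group action needed for Theorem \ref{thm.T} is constructed in Section \ref{sec.action}, and a lemma on hyperfinite subfactors is proved in the Appendix.

\section{A theorem of Ioana, Peterson and Popa and free towers} \label{sec.IPP}

The following is Theorem 4.3 of \cite{IPP}, applied to a suitable amplification of $T$ and phrased in terms of bimodules. In our applications $A$ is separable, so that non-separable $M_1,M_2$ can be replaced by separable subalgebras.

\begin{theorem}[Ioana-Peterson-Popa] \label{thm.IPP}
Let $M = M_1 *_A M_2$ be a II$_1$ factor and $T$ a II$_1$ factor with property (T). Every non-zero right-finite $T$-$M$-bimodule contains, for some $k \in \{1,2\}$, a non-zero right-finite $T$-$M_k$-subbimodule.
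\end{theorem}

\begin{definition}
A \emph{free tower} over a II$_1$ factor $M_0$ is an increasing family $(M_\be)_{\be \leq \kappa}$ of tracial von Neumann algebras, indexed by ordinals, with the following properties. For a limit ordinal $\be$, the algebra $M_\be$ is generated by the earlier ones. For every $\be < \kappa$,
$$M_{\be+1}^{t_\be} = M_\be^{t_\be} *_{A_\be} Q_\be \; ,$$
where $t_\be > 0$ and where $A_\be \subset Q_\be$ is a coarse inclusion of separable algebras, called a \emph{step}. We call $M = M_\kappa$ the \emph{top}. The \emph{bimodule of the step} is the $Q_\be$-$M$-bimodule $L_\be$ given by $Q_\be \subset M^{t_\be}$.
\end{definition}

The second statement below is a form of the control of intertwiners in Section 1 of \cite{IPP}.

\begin{proposition} \label{prop.tower}
In a free tower with top $M$, the following holds.
\begin{enumerate}
\item All inclusions $M_\be \subset M_\gamma$ are coarse and all $M_\be$ are factors.
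\item Let $D$ be diffuse and let $Y,Y'$ be right-finite $D$-$Q_\be$-bimodules, with $Y$ weakly mixing as a $D$-$A_\be$-bimodule. Then
$$\Hom(Y' \ot_{Q_\be} L_\be , Y \ot_{Q_\be} L_\be) = \Hom(Y',Y) \ot 1 \; .$$
Moreover, $Y \ot_{Q_\be} L_\be$ is disjoint from $Y'' \ot_{Q_\gamma} L_\gamma$ for all $\gamma < \be$ and all right-finite $D$-$Q_\gamma$-bimodules $Y''$.
\item Let $T$ be a property (T) II$_1$ factor that does not stably embed into $M_0$. For every non-zero right-finite $T$-$M$-bimodule $X$, there exist $\gamma$ and a right-finite $T$-$Q_\gamma$-bimodule $Y$ with $\Hom(Y \ot_{Q_\gamma} L_\gamma,X) \neq 0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\be$ and write $P = M_\be^{t_\be}$, $A = A_\be$, $Q = Q_\be$ and $P_1 = P *_A Q$.

1. In the decomposition of $L^2(P_1) \ominus L^2(P)$ by reduced words, every summand has a tensor factor $L^2(Q) \ominus L^2(A)$. So $M_\be \subset M_{\be+1}$ is coarse, and the general case follows from (F1). In particular, $M_0' \cap M = \C 1$.

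2. By 1 and (F3), we may replace $M$ by $P_1$. As a $Q$-$Q$-bimodule, $L^2(P_1)$ is of the form $L^2(Q) \oplus (L^2(Q) \ot_A W)$. By (F2), the $D$-central vectors of $Y \ot_Q L^2(P_1) \ot_Q \overline{Y'}$ lie in $Y \ot_Q \overline{Y'}$, which proves the formula. As a $Q$-$P$-bimodule, $L^2(P_1)$ is of the form $L^2(Q) \ot_A W'$. By (F2) again, $Y \ot_Q P_1$ is disjoint from $K \ot_P P_1$ for every right-finite $D$-$P$-bimodule $K$. This covers the earlier steps.

3. Let $\be$ be minimal such that $X$ contains a non-zero right-finite $T$-$M_\be$-subbimodule $H(\theta)$. By assumption, $\be \neq 0$. If $\be$ were a limit ordinal, the conditional expectations onto the amplifications of $M_\gamma$, $\gamma < \be$, would converge to the identity uniformly on the unit ball of $\theta(T)$, by property (T). Popa's intertwining criterion (Theorem 2.1 and Corollary 2.3 in \cite{P06}) would then contradict minimality. So $\be = \gamma+1$. Theorem \ref{thm.IPP} and minimality give a non-zero right-finite $T$-$Q_\gamma$-subbimodule $Y$ of $X \ot_M \overline{L_\gamma}$. We conclude by (F3).
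\end{proof}

We also need the separability argument of Connes \cite{Co}, used in a similar way in \cite{V1}.

\begin{lemma} \label{lem.count}
If $T$ is a property (T) II$_1$ factor, every family of pairwise disjoint non-zero right-finite $T$-$T$-bimodules is countable.
\end{lemma}
\begin{proof}
Otherwise, we find $n$, $c > 0$ and uncountably many pairwise disjoint $\theta_k : T \to p_k T^n p_k$ with $\Tr(p_k) \geq c$. Since $L^2(T^n)$ is separable, there are $k \neq l$ such that $\theta_k$ and $\theta_l$ are as close as we like on a given finite set containing $1$. Then $p_k p_l$ is an almost central vector in $p_k L^2(T^n) p_l$, with norm bounded below. Property (T) yields a non-zero central vector, contradicting (F3).
\end{proof}

\section{A building block whose embeddings can be listed} \label{sec.block}

From now on, $T = L(\SL(3,\Z))$. This is a II$_1$ factor with property (T). For a $T$-$T$-bimodule $Y$, denote by $Y^\circ$ the orthogonal complement of the subbimodule generated by the central vectors. So $Y \ominus Y^\circ$ is a multiple of $L^2(T)$.

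Let $\cK$ be the direct sum of a maximal family as in Lemma \ref{lem.count}. It is separable, and every right-finite $T$-$T$-bimodule is contained in a multiple of $\cK$. Apply Lemma \ref{lem.coarse} in the Appendix to $\cK \ot_T \overline{\cK}$. We get a coarse hyperfinite subfactor $R_0 \subset T$ such that
\begin{equation} \label{eq.generic}
Y^\circ \;\text{ and }\; (Y \ot_T \overline{Y'})^\circ \;\text{ are coarse $R_0$-$R_0$-bimodules}
\end{equation}
for all right-finite $T$-$T$-bimodules $Y,Y'$.

Consider the amenable ICC groups $\Sigma = \Z \wr \Z$ and $\Delta = \Z \wr \Sigma$. Identify $R_0 = L\Delta$ and put $R = L\Sigma$. Since $\Sigma$ is torsion free, it is malnormal in $\Delta$, so that $R \subset R_0$ is coarse. The character of order $3$ given by $\Delta \to \Sigma \to \Z \to \Z/3\Z$ defines an automorphism $\al$ of $R_0$. It preserves $R$, and both $\al$ and $\al^2$ are outer on $R$, because $\Sigma$ is ICC.

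Put $\Gamma = \Delta *_\Sigma \Delta$ and $Q_0 = L\Gamma = R_0 *_R R_0$, with its two embeddings $j_1,j_2 : R_0 \to Q_0$. By Theorem \ref{thm.IPP}, $T$ does not stably embed into $Q_0$. The group $\Gamma$ is torsion free and acts acylindrically and non-elementarily on its Bass-Serre tree. Such a group contains malnormal free subgroups of every finite rank, by Theorem 6.14 and Proposition 4.33 in \cite{DGO}. Given $m \geq 2$, fix a malnormal $\F_m < \Gamma$ and put $A = L\F_m$. Finally, define
$$Q = T *_{R_0} Q_0 *_{R_0} T \; ,$$
where the two embeddings $\eta_1,\eta_2 : T \to Q$ restrict on $R_0$ to $j_1$ and $j_2 \circ \al$. So $Q$ is generated by $\eta_1(T)$ and $\eta_2(T)$. It is the top of a free tower over $Q_0$ with two steps, which can be taken in either order and have bimodules $J_b = H(\eta_b)$. By Proposition \ref{prop.tower}, $Q$ is a II$_1$ factor and the inclusions $A \subset Q$ and $L\Sigma \subset Q$ are coarse.

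If $X$ is a left $Q$-module, $X_b$ denotes $X$ as a left $T$-module through $\eta_b$. We write ${}^\al Y$ for a left $R$-module $Y$ with the action twisted by $\al$. Thus $X_2 = {}^\al X_1$ as left $R$-modules.

\begin{lemma} \label{lem.Q}
\begin{enumerate}
\item Every right-finite $T$-$Q$-bimodule is weakly mixing as an $R$-$A$-bimodule.
\item Every right-finite $Q$-$Q$-bimodule is a multiple of $L^2(Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $T$ does not stably embed into $R_0$, Proposition \ref{prop.tower}.2 shows that for right-finite $Y$, every $T$-$Q$-subbimodule of $Y \ot_T J_b$ is of the form $Y' \ot_T J_b$. By Proposition \ref{prop.tower}.3 and a maximality argument, every right-finite $T$-$Q$-bimodule is of the form $(Y_1 \ot_T J_1) \oplus (Y_2 \ot_T J_2)$, with $Y_b$ right-finite.

1. It suffices to treat $Y^\circ \ot_T J_b$ and $J_b$. As a $T$-$Q_0$-bimodule, $J_b$ is of the form $L^2(T) \ot_{R_0} W$. So $Y^\circ \ot_T J_b$ is a coarse $R_0$-$Q_0$-bimodule by \eqref{eq.generic}. As an $R$-$A$-bimodule, and up to a twist by $\al$, $J_b$ is the direct sum of $\ell^2(\Gamma)$ and a coarse bimodule. Since $\Sigma$ is not virtually free, it has no finite orbit on $\Gamma/\F_m$. So $\ell^2(\Gamma)$ is weakly mixing.

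2. Let $U$ be a right-finite $Q$-$Q$-bimodule and write $U_a = \bigoplus_b Y_{ab} \ot_T J_b$ for $a = 1,2$. Suppose that $Y_{1b}^\circ \neq 0$. Since $U_2 = {}^\al U_1$, the $R$-$Q$-bimodule ${}^\al Y_{1b}^\circ \ot_T J_b$ is not disjoint from some $Y_{2c} \ot_T J_c$. By \eqref{eq.generic}, ${}^\al Y_{1b}^\circ$ is a weakly mixing $R$-$R_0$-bimodule. Apply Proposition \ref{prop.tower}.2, taking step $b$ last. We find that $c = b$ and that ${}^\al(Y_{1b}^\circ \ot_T \overline{Y_{2b}})$ has a non-zero $R$-central vector. But by \eqref{eq.generic} and the coarseness of $R \subset T$, this bimodule is the direct sum of a multiple of ${}^\al L^2(R)$ and a coarse bimodule. This contradicts the outerness of $\al$. So $Y_{1b}^\circ = 0$. In the same way, $Y_{2b}^\circ = 0$.

Hence $U_1$ and $U_2$ are direct sums of copies of $J_1$ and $J_2$. By (F3), the $R$-$Q$-bimodules $J_1$, $J_2 = {}^\al J_1$ and ${}^\al J_2$ are irreducible and pairwise inequivalent. So $U_2 = {}^\al U_1$ forces $U_1 \cong \C^n \ot J_1$ and $U_2 \cong \C^n \ot J_2$, and the two resulting identifications of $U$ with $\C^n \ot L^2(Q)$ differ by a scalar unitary matrix. Either of them is therefore linear for both $\eta_1(T)$ and $\eta_2(T)$, and hence for $Q$.
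\end{proof}

\begin{definition} \label{def.complete}
Let $P$ be a II$_1$ factor. A family $(L_s)$ of non-zero right-finite $Q$-$P$-bimodules is \emph{complete} if the following two conditions hold.
\begin{itemize}
\item[(a)] For every non-zero right-finite $T$-$P$-bimodule $X$, there exist $s$ and a right-finite $T$-$Q$-bimodule $Y$ with $\Hom(Y \ot_Q L_s,X) \neq 0$.
\item[(b)] If $D$ is diffuse and $Y,Y'$ are right-finite $D$-$Q$-bimodules that are weakly mixing as $D$-$A$-bimodules, then $\Hom(Y \ot_Q L_s,Y' \ot_Q L_r)$ equals $\Hom(Y,Y') \ot 1$ for $s = r$, and is zero for $s \neq r$.
\end{itemize}
\end{definition}

\begin{proposition} \label{prop.block}
If $(L_s)$ is complete, every right-finite $Q$-$P$-bimodule $X$ is a direct sum of copies of the $L_s$.
\end{proposition}

\begin{proof}
Since $T$ does not stably embed into $A$, condition (b) applies to all right-finite $T$-$Q$-bimodules. By (a), (b) and a maximality argument, $X_a = \bigoplus_s U_{as} \ot_Q L_s$ for $a = 1,2$, with right-finite $T$-$Q$-bimodules $U_{as}$. The identity map is an $R$-$P$-bimodular unitary ${}^\al X_1 \to X_2$. By Lemma \ref{lem.Q}.1 and (b) with $D = R$, it is of the form $\bigoplus_s f_s \ot 1$, for right $Q$-linear unitaries $f_s : U_{1s} \to U_{2s}$.

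So both $\eta_1(T)$ and $\eta_2(T)$ act on $X = \bigoplus_s U_{1s} \ot_Q L_s$ by operators $\bigoplus_s y_s \ot 1$, with $y_s$ right $Q$-linear. Then the same holds for $Q$. This makes every $U_{1s}$ a right-finite $Q$-$Q$-bimodule, and Lemma \ref{lem.Q}.2 ends the proof.
\end{proof}

\section{Equivariant amalgamated free products} \label{sec.ext}

Fix $\cC$, $\chi$ and a factor $N$ as in (F4). Write the image of $i \in I$ as $H(\psi_i)$, with $\psi_i : N \to p_i N^{n_i} p_i$ and $\psi_1 = \id$. Decomposing $i \ot j$ into irreducibles gives a finite set $\cB(i,j)$ of partial isometries $t$ with entries in $N$, each of a type $k(t) \in I$, such that $t^*t = p_{k(t)}$ and
\begin{equation} \label{eq.fusion}
(\id \ot \psi_j)\psi_i(y) = \sum_{t \in \cB(i,j)} t \, \psi_{k(t)}(y) \, t^* \; .
\end{equation}
We take $\cB(1,i) = \cB(i,1) = \{p_i\}$.

\begin{definition}
A \emph{$\cC$-extension} is a II$_1$ factor $M \supset N$ together with extensions of the $\psi_i$ to normal $^*$-homomorphisms $M \to p_i M^{n_i} p_i$, such that $\psi_1 = \id$, such that \eqref{eq.fusion} holds for all $y \in M$, and such that the $M$-$M$-bimodules $H_i = H(\psi_i)$ are irreducible and pairwise inequivalent.
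\end{definition}

In a $\cC$-extension, the compositions of the $\psi_i$ have the same intertwiners over $M$ as over $N$. Since $H_i \ot_M H_{\bar\imath}$ contains $L^2(M)$, we have $\overline{H_i} \cong H_{\bar\imath}$, so that $H_i$ is bifinite. We thus obtain a fully faithful unitary tensor functor $\cC \to \Bimod(M)$ with modulus $\chi$.

An isomorphism $\Theta$ between $\cC$-extensions is called \emph{equivariant} if it is the identity on $N$ and $(\id \ot \Theta)\psi_i(y) = \psi_i(\Theta(y))$ for all $i$ and $y$. By \eqref{eq.fusion}, if this formula holds for a given $y$ and all $i$, it also holds for the matrix entries of all $\psi_i(y)$.

For a $\cC$-extension $M$, define the semifinite algebras
$$\cM = p \Bigl( \B\Bigl(\bigoplus_{i} \C^{n_i}\Bigr) \ot M \Bigr) p \quad\text{with}\quad p = \bigoplus_i p_i \; , \qquad\text{and}\qquad B = \ell^\infty(I) \; .$$
We view $B \ot M \subset \cM$ by identifying $\delta_i \ot y$ with $\psi_i(y)$, placed in the $i$-th diagonal corner. Note that $\delta_1 \cM \delta_1 = M$.

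\begin{proposition} \label{prop.ext}
Let $M$ be a $\cC$-extension, $A_1 \subset M$ a von Neumann subalgebra and $A_1 \subset Q_1$ a coarse inclusion of separable algebras. There is a $\cC$-extension $M_1 = M \circledast_{A_1} Q_1$ containing $M$ and $Q_1$, whose maps $\psi_i$ extend those of $M$, such that
\begin{equation} \label{eq.afp}
\cM_1 = \cM *_{B \ot A_1} (B \ot Q_1) \; .
\end{equation}
It is generated by $M$ and the entries of the $\psi_i(Q_1)$, and is unique up to an equivariant isomorphism fixing $M$ and $Q_1$. It is the top of a free tower over $M$ that has, for every $i \in I$, one step $A_1 \subset Q_1$ with bimodule $H(\psi_i|_{Q_1})$.
\end{proposition}

\begin{proof}
Define the semifinite algebra $\cM_1$ by \eqref{eq.afp}, using the trace preserving conditional expectations, and put $M_1 = \delta_1 \cM_1 \delta_1$. As $\cM$ is a factor, $\cM \subset \cM_1$ is the amplification of $M \subset M_1$ by $p$. Define $\kappa_i : Q_1 \to p_i M_1^{n_i} p_i$ by $\kappa_i(q) = \delta_i \ot q$, and identify $Q_1$ with $\kappa_1(Q_1)$. Then $M$ and the entries of the $\kappa_i(Q_1)$ generate $M_1$.

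{\bf Step 1, the tower.} The subalgebras $(B \ot A_1) \vee (\delta_i \ot Q_1)$, $i \in I$, are free over $B \ot A_1$, because centered elements of two different ones have product zero. Together with $\cM$, they thus form a free family. Well-order $I$ and add them to $\cM$ one at a time. After cutting by $\delta_i$, the $i$-th addition is an amalgamated free product with $Q_1$ over $A_1$. So we get a free tower, and $M \subset M_1$ is a coarse inclusion of factors.

{\bf Step 2, extending $\psi_j$.} Fix $j$. Put $\cB = \bigsqcup_i \cB(i,j)$ and $e = \sum_{t \in \cB} e_{tt} \ot \delta_{k(t)}$. For $B \subset \cX \subset \cM_1$, write $\widetilde{\cX} = e(\B(\ell^2 \cB) \ot \cX)e$. Freeness is preserved by amplifying and by cutting with a projection in the amalgam. So $\widetilde{\cM}$ and $\widetilde{B} \ot Q_1$ are free over $\widetilde{B} \ot A_1$.

Conjugating $\id \ot \psi_j$ by the partial isometries $t \in \cB$, we get a normal unital embedding $\pi : \cM \to \widetilde{\cM}$ that scales the trace. By \eqref{eq.fusion}, we have $\pi(B) \subset \widetilde{B}$ and $\pi(b \ot y) = \pi(b) \ot y$ for $b \in B$, $y \in M$. Define $\pi$ on $B \ot Q_1$ by the same formula. We claim that
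\begin{equation} \label{eq.square}
E_{\widetilde{B} \ot A_1} \circ \pi = \pi \circ E_{B \ot A_1} \quad\text{on $\cM$ and on $B \ot Q_1$.}
\end{equation}
This is clear on $B \ot Q_1$ and on $B \ot M$. For $i,i' \in I$, the map $E_{\widetilde{B} \ot M} \circ \pi$ induces a bounded $M$-$M$-bimodular operator from $\delta_i L^2(\cM) \delta_{i'} = H_i \ot_M \overline{H_{i'}}$ to a multiple of $L^2(M)$. Since the $H_i$ are irreducible and inequivalent, the orthogonal complement of $\delta_i (B \ot M) \delta_{i'}$ has no non-zero central vectors. So the operator vanishes on this complement, which proves \eqref{eq.square}.

By \eqref{eq.square}, $\pi(\cM)$ and $\pi(B \ot Q_1)$ are free over $\pi(B \ot A_1)$. So $\pi$ extends to a normal embedding $\cM_1 \to \widetilde{\cM_1}$. Undoing the conjugation, we get an extension of $\id \ot \psi_j$ to $\cM_1$. It is the amplification of its restriction to the corner $M_1$, and we denote this restriction again by $\psi_j$. By construction,
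\begin{equation} \label{eq.kappa}
(\id \ot \psi_j)\kappa_i(q) = \sum_{t \in \cB(i,j)} t \, \kappa_{k(t)}(q) \, t^* \quad\text{for all}\;\; q \in Q_1 \; .
\end{equation}
Taking $i = 1$ gives $\psi_j|_{Q_1} = \kappa_j$, and taking $j = 1$ gives $\psi_1 = \id$.

{\bf Step 3, the relation \eqref{eq.fusion}.} It suffices to check it on the entries of $\kappa_l(q)$. Apply either side of \eqref{eq.fusion} entrywise to this matrix and use \eqref{eq.kappa}. In both cases we get $\sum_{r \in I} \sum_s s \, \kappa_r(q) s^*$, where $s$ runs through an orthonormal basis of the intertwiners, over $N$, from $\psi_r$ to the composition of $\psi_l$, $\psi_i$ and $\psi_j$. This sum does not depend on the choice of bases, so the two sides agree.

The $H_i$ stay irreducible and inequivalent by (F3). Uniqueness follows from the uniqueness of \eqref{eq.afp} and the remark on equivariance above.
\end{proof}

The operation $\circledast$ can be iterated transfinitely. At limit stages, the $\psi_i$ extend by continuity because they scale the trace. The result is the top of a free tower over $N$, and it is a $\cC$-extension by (F3).

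We write $M\la x \ra = M \circledast_\C L\Z$, where $x$ is the generator of $\Z$. Cutting \eqref{eq.afp} by $\delta_1$ shows that $x$ is a Haar unitary that is free from $M$.

\begin{lemma} \label{lem.moves}
Let $M$ be a $\cC$-extension.
\begin{enumerate}
\item If $A_1,A_2 \subset M$, then $(M \circledast_{A_1} Q_1) \circledast_{A_2} Q_2 \cong (M \circledast_{A_2} Q_2) \circledast_{A_1} Q_1$, by an equivariant isomorphism fixing $M$, $Q_1$ and $Q_2$.
\item If $y,z \in \cU(M)$, there is an equivariant automorphism of $M\la x \ra$ that fixes $M$ and maps $x$ to $y x^{-1} z$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. In both cases, the semifinite algebra is the amalgamated free product over $\cM$ of the two algebras $\cM *_{B \ot A_k} (B \ot Q_k)$.

2. Put $u = 1 \ot x$. Formula \eqref{eq.afp} says that $u$ commutes with $B$, that $\cM$ and $u$ are generating, and that
$$E_\cM(u^{\eps_0} m_1 u^{\eps_1} \cdots m_n u^{\eps_n}) = 0$$
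whenever $n \geq 0$, $\eps_l = \pm 1$, $m_l \in \cM$, and $E_B(m_l) = 0$ for every $l$ with $\eps_{l-1} \neq \eps_l$. The unitaries $1 \ot y$ and $1 \ot z$ belong to $B' \cap \cM$. So $1 \ot y x^{-1} z$ has the same three properties, and uniqueness applies.
\end{proof}

\section{Proof of the main theorems} \label{sec.proof}

We keep $N$ and the $\psi_i$ as in Section \ref{sec.ext}. Recall that $T$ does not stably embed into $N$, $L\Z$ or $L\F_2$.

\begin{proof}[Proof of Theorem \ref{thm.all}]
Take $A \subset Q$ as in Section \ref{sec.block}, with $m = 5$. Choose an infinite set $\cX \subset \cU(N)$ that contains $1$ and generates $N$. By the theorem of Vop\v{e}nka, Pultr and Hedrl\'{\i}n \cite{VPH}, there is a relation $\cR \subset \cX \times \cX$ such that the identity is the only map $f : \cX \to \cX$ with $(f \times f)(\cR) \subset \cR$. Put $\zeta = \sqrt{-1}$ and
$$\Omega = \{(1,u,u) \mid u \in \cX\} \cup \{(-1,u,v) \mid u,v \in \cX\} \cup \{(\zeta,u,v) \mid (u,v) \in \cR\} \subset \cU(N)^3 \; .$$
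Let $A_0 = L\F_2$, with generators $a,b$, and form $(N \circledast_\C A_0)\la c_1 \ra\la c_2 \ra\la c_3 \ra$. For every $\om \in \Omega$, the elements $a,b,\om_1 c_1,\om_2 c_2,\om_3 c_3$ are free Haar unitaries, which we identify with the generators of $A$. Apply $\circledast_A Q$ successively to all these copies of $A$. We get a $\cC$-extension $M$ with embeddings $\iota_\om : Q \to M$.

By Proposition \ref{prop.tower}, the family $H(\psi_i \iota_\om)$, indexed by $I \times \Omega$, is complete. By Proposition \ref{prop.tower}.2 for the steps $\C \subset A_0$, the $H_i$ are irreducible and pairwise inequivalent as $A_0$-$M$-bimodules.

Let $X$ be a right-finite $M$-$M$-bimodule, with left action $\theta$. By Proposition \ref{prop.block}, every $\theta \iota_\om$ is a direct sum of copies of the $\psi_i \iota_{\om'}$. In particular, we may identify $X = \bigoplus_i V_i \ot H_i$ as $A_0$-$M$-bimodules, with finite-dimensional $V_i$. Denote by $\lambda = \bigoplus_i 1 \ot \psi_i$ the natural left action. The $A_0$-$M$-bimodular operators on $X$ form the algebra $\cD = \prod_i \B(V_i) \ot 1$, which commutes with $\lambda(M)$. Since all $\iota_\om$ agree on the first two generators of $A$, there is for every $\om$ a partition of unity by projections $(e_{\om,\om'})_{\om' \in \Omega}$ in $\cD$ with
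$$\theta(\iota_\om(q)) = \sum_{\om'} e_{\om,\om'} \, \lambda(\iota_{\om'}(q)) \quad\text{for all}\;\; q \in Q \; .$$
Hence, for $l = 1,2,3$,
$$\theta(\om_l c_l) \lambda(c_l)^* = \sum_{u'} f^l_{\om_l,u'} \, \lambda(u') \quad\text{where}\quad f^l_{\om_l,u'} = \sum_{\om' : \, \om'_l = u'} e_{\om,\om'} \; .$$
The projections $f^l_{\om_l,u'}$ indeed only depend on $\om$ through $\om_l$. For if two partitions of unity in $\cD$ satisfy $\sum_u f_u \lambda(u) = \sum_u f'_u \lambda(u)$, then $f_u f'_v \lambda(u-v) = 0$, so that $f_u f'_v = 0$ for $u \neq v$ and $f = f'$.

Take $l = 1$ and put $w = \theta(c_1)\lambda(c_1)^*$. The spectra of $w$, $-w$ and $\zeta w$ all lie in $\{1,-1,\zeta\}$. So $w = 1$, and $e_{\om,\om'} = 0$ unless $\om_1 = \om'_1$. The three kinds of triples now give the following.
\begin{itemize}
\item From $(1,u,u)$, we get $f^2_{u,u'} = f^3_{u,u'} =: f_{u,u'}$.
\item From $(-1,u,v)$, we get that all $f_{u,u'}$ commute.
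\item From $(\zeta,u,v)$, we get $f_{u,u'} f_{v,v'} = 0$ if $(u,v) \in \cR$ and $(u',v') \notin \cR$.
\end{itemize}
So every $V_i$ has a basis of common eigenvectors, and each of them defines a map $u \mapsto u'$ preserving $\cR$. This map is the identity. Therefore $e_{\om,\om} = 1$ for all $\om$. Thus $\theta = \lambda$ on the von Neumann algebra $M_1$ generated by the $\iota_\om(Q)$, which contains $N,a,b,c_1,c_2,c_3$.

We have shown that every right-finite $M$-$M$-bimodule is, as an $M_1$-$M$-bimodule, a direct sum of copies of the $H_i$. By (F3), the $H_i$ are irreducible and inequivalent as $N$-$M$-bimodules. So every $N$-$M$-bimodular map between right-finite $M$-$M$-bimodules is $M_1$-linear. Apply this to the identity map on $p_i(\C^{n_i} \ot X)$, equipped with the two left actions $(\id \ot \theta)\psi_i$ and $(\id \ot \lambda)\psi_i$. We find that $\theta = \lambda$ on the entries of all $\psi_i(M_1)$. These generate $M$, so that $\theta = \lambda$.

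Finally, a bifinite bimodule has only finitely many irreducible summands. So the fully faithful functor $\cC \to \Bimod(M)$ is an equivalence.
\end{proof}

For Theorem \ref{thm.T}, we use the following group. Take a $3 \times 3$ generalized Cartan matrix with $a_{kl} a_{lk} = 2$ for $k \neq l$. Its Weyl group is the hyperbolic $(4,4,4)$ triangle group. Let $\Lambda$ be the associated split simply connected Kac-Moody group over a finite field with more than $1764^3$ elements, divided by its center. It has the following properties.

\begin{itemize}
\item[($\Lambda$1)] $\Lambda$ is infinite, finitely generated, simple and has property (T). This is the simple Kazhdan group corollary of Caprace and R\'emy \cite{CR}, which uses \cite{DJ}. As finitely generated linear groups are residually finite, all finite-dimensional unitary representations of $\Lambda$ are trivial.
\item[($\Lambda$2)] $\Lambda$ acts on two hyperbolic graphs $\mathcal{G}_\pm$ of bounded degree, and the action on $\mathcal{G}_+ \times \mathcal{G}_-$ is proper. These are the chamber graphs of the twin buildings \cite{CR}. They are hyperbolic because the buildings are CAT$(-1)$ and tiled by compact triangles \cite{Da}.
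\item[($\Lambda$3)] The orbit map to $\mathcal{G}_+$ is a quasi-isometric embedding on a free subgroup of rank two. Indeed, apartments are isometrically embedded, and a quasi-convex free subgroup of the Weyl group lifts to the stabilizer of an apartment.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm.T}]
Countability is necessary by Lemma \ref{lem.count}. Assume that $I$ is countable. Let $S \ni e$ be a finite generating set of $\Lambda$ and take $A \subset Q$ as in Section \ref{sec.block}, with $m = 2|S|+1$. Theorem \ref{thm.action} below provides a $\cC$-extension $M$, an action $\si$ of $\Lambda$ by equivariant automorphisms, embeddings $\iota_v : Q \to M$ and unitaries $a_v,b_v,x_v$, indexed by $v \in \Lambda$. We show that
$$P = M \rtimes \Lambda$$
is the required factor. Put $\psi_i(u_g) = p_i(1 \ot u_g)$. Since $\si$ is equivariant, this extends $\psi_i$ to $P$, and \eqref{eq.fusion} still holds.

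{\bf Step 1. $P$ is a $\cC$-extension and the $Q$-$P$-bimodules $H(\psi_i \iota_e)$, $i \in I$, form a complete family.} If $w = \sum_g w_g u_g$ intertwines two homomorphisms $\rho,\rho'$ with values in matrices over $M$, then $w_g$ intertwines $(\id \ot \si_g)\rho$ and $\rho'$. Moreover, $(\id \ot \si_g)\psi_i \iota_e = \psi_i \iota_g$. So Proposition \ref{prop.tower}.2, applied to the steps $A \subset Q$, gives condition (b) of Definition \ref{def.complete}.

Put $A_0 = \{a_e,b_e\}''$. The same argument for the steps $\C \subset L\F_2$ shows that the $H_i$ are irreducible and pairwise inequivalent as $A_0$-$P$-bimodules. In particular, $P$ is a factor and a $\cC$-extension.

By Lemma \ref{lem.locate} below, a non-zero right-finite $T$-$P$-bimodule contains a non-zero right-finite $T$-$M$-subbimodule. By Proposition \ref{prop.tower}.3 and (F3), it is then not disjoint from some $Y \ot_Q H(\psi_i \iota_v)$. Since $\psi_i(u_v)$ conjugates $\psi_i \iota_e$ to $\psi_i \iota_v$, condition (a) holds.

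{\bf Step 2. $P$ has property (T).} Let $\xi$ be a unit vector in a $P$-$P$-bimodule that almost commutes with $x_e$ and the $u_s$, $s \in S$. By property (T) of $\Lambda$, we can fix the precision so that $\|y \xi y^* - \xi\| \leq 1/20$ for $y = x_e$ and for all $y = u_g$. Since $x_v = u_v x_e u_v^*$ and the products $x_{v_1} x_{v_2} x_{v_3}$ are dense in $\cU(M)$, every element of $\cU(M)$ moves $\xi$ by at most $9/20$. So the group $\{y u_g \mid y \in \cU(M), g \in \Lambda\}$ moves $\xi$ by at most $1/2$. The element of minimal norm in the closed convex hull of the orbit is non-zero and $P$-central.

{\bf Step 3, the bimodules of $P$.} Let $X$ be a right-finite $P$-$P$-bimodule, with left action $\theta$. By Step 1 and Proposition \ref{prop.block}, we can identify $X = \bigoplus_i V_i \ot H_i$, with finite-dimensional $V_i$, in such a way that $\theta$ agrees on $\iota_e(Q)$ with $\lambda = \bigoplus_i 1 \ot \psi_i$. The $A_0$-$P$-bimodular operators form the algebra $\cD = \prod_i \B(V_i) \ot 1$, which commutes with $\lambda(P)$.

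Put $c_g = \lambda(u_g)^* \theta(u_g)$. For $s \in S$, both $A_0$ and $u_s A_0 u_s^* = \{a_s,b_s\}''$ lie in $\iota_e(Q)$. So $c_s$ commutes with $\lambda(A_0)$ and belongs to $\cD$. It follows that $g \mapsto c_g$ is a homomorphism $\Lambda \to \cU(\cD)$. By ($\Lambda$1), it is trivial. So $\theta$ and $\lambda$ agree on $x_e$ and on all $u_g$. These generate $P$, and we conclude that $\theta = \lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Apply Theorem \ref{thm.T}. For 1, take the trivial category, and see \cite{V1} for the statement on subfactors. For 2, take the category of finite-dimensional $G$-graded Hilbert spaces, with modulus $\chi$. The invertible bimodules then form the group $G$. Their right dimensions make up the fundamental group, and those of dimension $1$ make up $\Out(M)$. For 3, write the number as $\delta^2$ and take the Temperley-Lieb-Jones category, whose generating irreducible object $i$ has $d(i) = \delta$. Then $\psi_i(M) \subset p_i M^{n_i} p_i$ is irreducible of index $\delta^2$.
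\end{proof}

The next lemma uses a rigidity property of completely bounded multipliers, close to property (T$^*$) of \cite{HKL}.

\begin{lemma} \label{lem.locate}
Let $\Lambda$ act on a II$_1$ factor $M$, such that $P = M \rtimes \Lambda$ is a factor. Every non-zero right-finite $T$-$P$-bimodule contains a non-zero right-finite $T$-$M$-subbimodule.
\end{lemma}

\begin{proof}
Put $G = \SL(3,\Z)$. By de la Salle's Theorem 1.3 in \cite{dlS}, there are finitely supported probability measures $\mu_n$ on $G$ and $\eps_n \to 0$ with the following property. Let $X_0,X_2$ be Banach spaces and $X_1$ a Hilbert space. Let $\pi_k(g) : X_k \to X_{k+1}$, $k = 0,1$, be operators of norm at most $L$, such that $\pi(gh) := \pi_1(g)\pi_0(h)$ only depends on $gh$. Then there is an operator $\Pi$ with $\|\pi(\mu_n) - \Pi\| \leq \eps_n L^2$ and with $\pi(\delta_k * \mu_n * \delta_h) \to \Pi$ for all $k,h \in G$.

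Let $f$ be a Herz-Schur multiplier on $G$ of norm at most $C$. Write $f(gh) = \la \xi(h),\eta(g) \ra$, with vectors of norm at most $\sqrt{C}$ in a Hilbert space $X_1$. Take $X_0 = \ell^1(G)$, $X_2 = \ell^\infty(G)$, $\pi_0(g)\delta_h = \xi(gh)$ and $\pi_1(g)\zeta = (\la \zeta,\eta(kg) \ra)_k$. Then $\pi(g)$ has matrix $(f(kgh))_{k,h}$, and all matrix entries of $\Pi$ are equal. So,
\begin{equation} \label{eq.dlS}
\Bigl| \sum_g \mu_n(g) \bigl(f(gh) - f(g)\bigr) \Bigr| \leq 2 C \eps_n \quad\text{for all}\;\; h \in G \; .
\end{equation}

By Theorem 1 in \cite{Oz}, the kernels $r^{d(x,y)}$, $0 < r < 1$, on a hyperbolic graph of bounded degree are Schur multipliers of uniformly bounded norm. Fix vertices $o_\pm \in \mathcal{G}_\pm$. By ($\Lambda$2), the functions $\varphi_r(v) = r^{d(o_+,vo_+) + d(o_-,vo_-)}$ belong to $c_0(\Lambda)$ and are Herz-Schur multipliers of norm at most some constant $C$. They define normal maps $\Phi_r(y u_v) = \varphi_r(v) y u_v$ on $P$ with $\|\Phi_r\|_{\rm cb} \leq C$.

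Write the given bimodule as $H(\theta)$, with $\theta : T \to pP^lp$ and $p \in M^l$, and view $G \subset \cU(T)$. With $\tau$ the tracial state of $pP^lp$, put
$$f_r(g) = \tau\bigl(\theta(g)^* (\id \ot \Phi_r)(\theta(g))\bigr) \; .$$
By the factorization theorem for completely bounded maps, $f_r$ is a Herz-Schur multiplier of norm at most $C$. Also, $f_r \to 1$ pointwise as $r \to 1$. Fix $n$ with $2C\eps_n < 1/2$, and then $r$ with $|\sum_g \mu_n(g) f_r(g)| > 1/2$.

If the conclusion fails, Popa's criterion \cite{P06} gives a sequence $h_k \in G$ such that, for every $g \in G$, each Fourier coefficient of $\theta(gh_k)$ tends to zero in $\|\cdot\|_2$. Since $\varphi_r \in c_0(\Lambda)$, we get $f_r(gh_k) \to 0$ for every $g$. This contradicts \eqref{eq.dlS}.
\end{proof}

\section{Realizing bounded generation by a single orbit} \label{sec.action}

Assume that $I$ is countable and $N$ is separable. Let $S \subset \Lambda$ be a finite set containing $e$. Take $A \subset Q$ with $m = 2|S|+1$, and denote the free generators of $A$ by $\mathsf{x}$ and $\mathsf{a}_s,\mathsf{b}_s$, $s \in S$.

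\begin{theorem} \label{thm.action}
There exist a separable $\cC$-extension $M$, an action $\si$ of $\Lambda$ on $M$ by equivariant automorphisms, and, for $v \in \Lambda$, embeddings $\iota_v : Q \to M$ and unitaries $a_v,b_v,x_v \in M$, with the following properties.
\begin{enumerate}
\item We have $\si_g \iota_v = \iota_{gv}$, $\iota_v(\mathsf{a}_s) = a_{vs}$, $\iota_v(\mathsf{b}_s) = b_{vs}$ and $\iota_v(\mathsf{x}) = x_v$.
\item $M$ is the top of a free tower over $N$. For every $(i,v) \in I \times \Lambda$, the tower has one step $\C \subset L\F_2$ with bimodule $H(\psi_i|_{\{a_v,b_v\}''})$ and one step $A \subset Q$ with bimodule $H(\psi_i \iota_v)$. All other steps are $\C \subset L\Z$.
\item The products $x_{v_1} x_{v_2} x_{v_3}$ are $\|\cdot\|_2$-dense in $\cU(M)$.
\end{enumerate}
\end{theorem}

We impose the third property through a $\Lambda$-invariant system of relations, which we solve one at a time, moving away from a base point. The following lemma of small cancellation type shows that each relation can be solved for at least two of its three unknowns. Since two such pairs always intersect, the result will not depend on the base point. We write $|g| = d(o_+,go_+)$.

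\begin{lemma} \label{lem.comb}
Let $F_n \subset \Lambda$, $n \geq 0$, be finite sets. There exist distinct elements $g_{n,1},g_{n,2},g_{n,3} \in \Lambda - F_n$ and, for every $\rho = (h,n) \in \Lambda \times \N$, a subset $O(\rho)$ of $W(\rho) := \{hg_{n,1},hg_{n,2},hg_{n,3}\}$, such that
\begin{itemize}
\item[\rm (i)] every $O(\rho)$ has at least two elements;
\item[\rm (ii)] the sets $O(\rho)$ are pairwise disjoint;
\item[\rm (iii)] $|v| < |v'|$ whenever $v \in (W(\rho) \cup hF_n) - O(\rho)$ and $v' \in O(\rho)$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $(g|h) = \frac12(|g| + |h| - |g^{-1}h|)$. By hyperbolicity, there is $\delta \geq 0$ with $(g|g') \geq \min\{(h|g),(h|g')\} - \delta$ for all $g,g',h$. Let $y,z$ be free generators of the subgroup in ($\Lambda$3). For $j \geq 1$, put $g_j = y^j z^{m_j} y^{-j}$, where $m_j \geq 1$. If $j < j'$, the geodesics in the free group from $g_j$ to $g_{j'}$ and from $g_j^{-1}$ to $g_{j'}^{-1}$ pass through $y^j$. By the stability of quasi-geodesics, there is a constant $C > 0$, independent of the $m_j$, such that
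\begin{equation} \label{eq.gromov}
(g_j|g_{j'}) \leq Cj \quad\text{and}\quad (g_j^{-1}|g_{j'}^{-1}) \leq Cj \quad\text{for all}\;\; j < j' \; .
\end{equation}
Choose $t_n > 0$ larger than all $|f|$, $f \in F_n$. For $j = 3n+k$ with $k \in \{1,2,3\}$, choose $m_j$ so large that $|g_j| > t_n + 2(Cj + \delta)$, and put $g_{n,k} = g_j$. Define
$$O(h,n) = \{v \in W(h,n) \mid |v| \geq |h| + t_n\} \; .$$
Then (iii) is obvious.

If $hg_j \in W(h,n) - O(h,n)$, then $(h^{-1}|g_j) > \frac12(|g_j| - t_n) > Cj + \delta$. By \eqref{eq.gromov}, this happens for at most one $j$, which proves (i).

If $v = hg_j \in O(h,n)$, then $(v^{-1}|g_j^{-1}) = \frac12(|v| + |g_j| - |h|) > Cj + \delta$. By \eqref{eq.gromov}, $v$ determines $j$, and hence $n$ and $h$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.action}]
Starting from $N$, apply $\circledast_\C L\F_2$ once for every $v \in \Lambda$, and call the new generators $a_v,b_v$. Denote the result by $Z$. By Lemma \ref{lem.moves}.1, the order is irrelevant, so that left translation of the indices defines equivariant automorphisms of $Z$.

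Fix countable generating subsets of $N$ and of $Q$. Let $\cP$ be the free unital $^*$-algebra over $\mathbb{Q}(\sqrt{-1})$ on the chosen generators of $N$ and on symbols $[v,q,i,k,l]$. Here $v \in \Lambda$, $q$ is a chosen generator of $Q$, $i \in I$ and $1 \leq k,l \leq n_i$. The group $\Lambda$ acts on $\cP$ by left translation of $v$. In a $\cC$-extension in which the relevant $\iota_v$ are defined, an element $w \in \cP$ has a value $\ev(w)$, obtained by replacing $[v,q,i,k,l]$ with the $(k,l)$-entry of $\psi_i(\iota_v(q))$.

Enumerate the self-adjoint elements of $\cP$ as $w_0,w_1,\ldots$. Let $F_n$ be the finite set of $v \in \Lambda$ occurring in $w_n$, and apply Lemma \ref{lem.comb}. For every $\rho = (h,n)$, we shall impose the relation
\begin{equation} \label{eq.rel}
x_{hg_{n,1}} \, x_{hg_{n,2}} \, x_{hg_{n,3}} = \exp\bigl(\sqrt{-1} \, \ev(h \cdot w_n)\bigr) \; .
\end{equation}

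{\bf Step 1, construction of $M$.} Choose an element $\ell(\rho) \in O(\rho)$ for every $\rho$. By (ii), the map $\ell$ is injective. Consider the following operations on a $\cC$-extension $M' \supset Z$.
\begin{itemize}
\item[($\mathrm{A}_v$)] For $v$ outside the range of $\ell$, replace $M'$ by $M'\la x_v \ra$. This is always allowed.
\item[($\mathrm{B}_\rho$)] For $\rho = (h,n)$, define the unitary $x_{\ell(\rho)} \in M'$ by \eqref{eq.rel}. This is allowed once $x_v$ is defined for the other two $v \in W(\rho)$ and $\iota_v$ is defined for all $v \in hF_n$.
\item[($\mathrm{C}_v$)] For $v \in \Lambda$, embed $A$ into $M'$ by $\mathsf{a}_s \mapsto a_{vs}$, $\mathsf{b}_s \mapsto b_{vs}$, $\mathsf{x} \mapsto x_v$. Replace $M'$ by $M' \circledast_A Q$ and let $\iota_v$ be the inclusion of $Q$. This is allowed once $x_v$ is defined and is a Haar unitary that is free from $Z$.
\end{itemize}
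A \emph{schedule} is a sequence, starting from $Z$, in which each operation occurs exactly once, at a moment when it is allowed. We show that a schedule exists.

Partition $\Lambda$ into \emph{blocks}: the sets $O(\rho)$ and the remaining singletons. Say that the block $O(\rho)$ \emph{requires} the blocks that meet $(W(\rho) \cup hF_n) - O(\rho)$. There are finitely many of these, and by (iii) the minimum of $|\cdot|$ is strictly smaller on each of them than on $O(\rho)$. So every block requires, directly or indirectly, only finitely many blocks. We can therefore list the blocks in a sequence in which each comes after those it requires.

Treat the blocks in this order. For a singleton $\{v\}$, perform ($\mathrm{A}_v$) and ($\mathrm{C}_v$). For $O(\rho)$, put $v = \ell(\rho)$ and use (i) to pick $v' \in O(\rho) - \{v\}$. Perform ($\mathrm{A}_{v''}$) if $O(\rho)$ has a third element $v''$, and let $M'$ be the current factor. Then perform ($\mathrm{A}_{v'}$) and ($\mathrm{B}_\rho$). Solving \eqref{eq.rel} gives
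\begin{equation} \label{eq.flip}
x_v = y \, x_{v'}^{-1} z \quad\text{with}\;\; y,z \in \cU(M') \; .
\end{equation}
By Lemma \ref{lem.moves}.2, $x_v$ is a Haar unitary that is free from $M'$. So we can now perform the operation (C) for every element of the block.

Let $M$ be the resulting $\cC$-extension. It satisfies property 2 by Proposition \ref{prop.ext}. Since $a_v,b_v,x_v \in \iota_v(Q)$, the $^*$-algebra $\ev(\cP)$ generates $M$. By the Kaplansky density theorem, the unitaries $\exp(\sqrt{-1}\,\ev(w_n))$ are dense in $\cU(M)$. So \eqref{eq.rel} gives property 3. It remains to prove that the functional $\tau \circ \ev$ on $\cP$ is $\Lambda$-invariant.

{\bf Step 2. For fixed $\ell$, all schedules give the same functional.} An operation that is allowed at some moment stays allowed. If two consecutive operations are both allowed before the first of them, exchanging them does not change the result, up to an equivariant isomorphism that preserves $Z$ and all $x_v$ and $\iota_v$. This is Lemma \ref{lem.moves}.1, and it is obvious if one of the two is of type (B).

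Take two schedules. By finitely many exchanges in the first, we bring the initial operation of the second to the front. Continuing in this way, we can make any finite initial segments agree. Since $\tau(\ev(w))$ is determined after finitely many operations, the two functionals coincide.

{\bf Step 3. The functional does not depend on $\ell$.} Use the schedule of Step 1 with a fixed order of the blocks. Only finitely many blocks matter for a given $w$, so that it suffices to change a single value $\ell(\rho)$ from $v$ to $v'$. By \eqref{eq.flip} and Lemma \ref{lem.moves}.2, adjoining $x_{v'}$ and solving for $x_v$ gives the same result as adjoining $x_v$ and solving for $x_{v'}$. We denote the common functional by $\tau_O$.

{\bf Step 4, invariance.} Fix $g \in \Lambda$ and put $O'(h,n) = g \, O(g^{-1}h,n) \subset W(h,n)$. These sets satisfy (i), (ii) and (iii), with $|v|$ replaced by $|g^{-1}v|$. So Steps 1 to 3 apply to $O'$, and translating all indices by $g$ shows that $\tau_{O'}(g \cdot w) = \tau_O(w)$ for all $w \in \cP$.

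Since $W(\rho)$ has three elements, (i) allows us to choose $\ell(\rho) \in O(\rho) \cap O'(\rho)$ for every $\rho$. The operations only depend on $\ell$. So the constructions for $O$ and $O'$ are two schedules of the same operations, and Step 2 gives $\tau_{O'} = \tau_O$. Thus $\tau_O$ is $\Lambda$-invariant.

We can therefore define an action $\si$ on $M$ by $\si_g(\ev(w)) = \ev(g \cdot w)$. It fixes $N$ and satisfies $(\id \ot \si_g)\psi_i \iota_v = \psi_i \iota_{gv}$. Taking $i = 1$ gives property 1. Since $N$ and the entries of the $\psi_i \iota_v(Q)$ generate $M$, every $\si_g$ is equivariant.
\end{proof}

\section{Appendix. Coarse hyperfinite subfactors}

Popa proved in \cite{P21} that every separable II$_1$ factor has a coarse hyperfinite subfactor. We need a version with an additional bimodule, and we include a proof along the lines of his inductive constructions in \cite{P81,P21}.

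\begin{lemma} \label{lem.coarse}
Let $T$ be any separable II$_1$ factor and $\cH$ a separable $T$-$T$-bimodule. There is a hyperfinite II$_1$ subfactor $R_0 \subset T$ such that $L^2(T) \ominus L^2(R_0)$ and $\cH^\circ$ are coarse $R_0$-$R_0$-bimodules.
\end{lemma}

\begin{proof}
{\bf Claim.} Let $P$ be a II$_1$ factor and $\eps > 0$. Let $F,F'$ be finite sets of vectors in a $P$-$P$-bimodule, with $F$ orthogonal to the central vectors. There is a unital copy of $\mathrm{M}_2(\C)$ in $P$ whose Pauli matrices $1 = e_0,e_1,e_2,e_3$ satisfy
$$|\la e_a \xi e_b,\eta \ra| < \eps \quad\text{for all}\;\; (a,b) \neq (0,0), \; \xi \in F, \; \eta \in F' \; .$$

For a unital matrix subalgebra $D \subset P$, let $\Pi_D$ be the projection onto the $D$-central vectors. Let $\xi_0$ be the direct sum of the vectors in $F$, and suppose that $\xi_1 = \Pi_D \xi_0 \neq 0$. The element of minimal norm in the closed convex hull of $\{u \xi_1 u^* \mid u \in \cU(D' \cap P)\}$ is $P$-central, and hence zero. So $\|u \xi_1 u^* - \xi_1\| > \|\xi_1\|$ for some such $u$. After a small perturbation, $u$ lies in a matrix subalgebra $D_1 \supset D$, and then $\|\Pi_{D_1} \xi_0\|^2 \leq \frac34 \|\xi_1\|^2$. Iterating, we find $D \cong \mathrm{M}_k(\C)$, with $k$ even and arbitrarily large, such that $\|\Pi_D \xi_0\|$ is arbitrarily small.

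Fix Pauli matrices $e_a \in D$ and consider the function $w \mapsto \la w e_a w^* \xi \, w e_b w^*,\eta \ra$ on $\mathrm{SU}(k)$, where $(a,b) \neq (0,0)$. Every $D$-$D$-bimodule is a multiple of $L^2(D)$. So by Schur's lemma, the mean of this function is
$$\tau(e_a e_b) \Bigl( \la \Pi_D \xi,\eta \ra - \frac{1}{k^2-1} \la \xi - \Pi_D \xi,\eta \ra \Bigr) \; ,$$
which is small. The function is $4\|\xi\|\,\|\eta\|$-Lipschitz for the operator norm, and hence for the non-normalized Hilbert-Schmidt norm. By concentration of measure \cite{GM}, it is close to its mean with probability tending to $1$ as $k \to \infty$. This proves the claim.

Take dense sequences $(\xi_j)$ in $\cH^\circ$ and $(y_j)$ in $L^2(T)$. We construct increasing subalgebras $D_n \cong \mathrm{M}_2(\C)^{\ot n}$ of $T$, with increasing orthonormal bases $\cE_n$ consisting of tensor products of Pauli matrices. Given $D_n$, put $P = D_n' \cap T$ and $y_{j,n} = y_j - E_{D_n}(y_j)$. Since $T = D_n \ot P$, the bimodule $\cH^\circ$ has no non-zero $P$-central vectors, and $y_{j,n}$ is orthogonal to the $P$-central vectors of $L^2(T)$. By the claim, we can choose $D_{n+1} = D_n \ot \mathrm{M}_2(\C)$ such that
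$$|\la g \xi_j h,\xi_j \ra| \leq 10^{-n} \; , \quad |\la g y_{j,n} h,y_{j,n} \ra| \leq 10^{-n} \quad\text{and}\quad \|y_{j,n+1} - y_{j,n}\|_2 \leq 10^{-n}$$
for all $j \leq n$ and all $(g,h) \in \cE_{n+1}^2 - \cE_n^2$.

Let $R_0$ be generated by the $D_n$, and let $\zeta$ be one of the vectors $\xi_j$ or $y_j - E_{R_0}(y_j)$. Then $|\la g \zeta h,\zeta \ra|$ is bounded by a constant times $10^{-n}$ on $\cE_{n+1}^2 - \cE_n^2$, a set with less than $16^{n+1}$ elements. So these coefficients are square summable, and the functional $g \ot h^{\rm op} \mapsto \la g \zeta h,\zeta \ra$ is given by a vector in $L^2(R_0 \ot R_0^{\rm op})$. It is therefore normal, which means that $\zeta$ generates a coarse bimodule. These vectors $\zeta$ are dense in $\cH^\circ$ and in $L^2(T) \ominus L^2(R_0)$, and the lemma follows.
\end{proof}

\begin{thebibliography}{CDHK}\setlength{\itemsep}{-1mm}

\bibitem[BHP]{BHP} {\sc A. Brothier, M. Hartglass \& D. Penneys}, Rigid C$^*$-tensor categories of bimodules over interpolated free group factors. {\it J. Math. Phys.} {\bf 53} (2012).

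\bibitem[CR]{CR} {\sc P.-E. Caprace \& B. R\'emy}, Simplicity and superrigidity of twin building lattices. {\it Invent. Math.} {\bf 176} (2009).

\bibitem[CDHK]{CDHK} {\sc I. Chifan, S. Das, C. Houdayer \& K. Khan}, Examples of property (T) II$_1$ factors with trivial fundamental group. {\it Amer. J. Math.} {\bf 146} (2024).

\bibitem[CIOS]{CIOS} {\sc I. Chifan, A. Ioana, D. Osin \& B. Sun}, Wreath-like products of groups and their von Neumann algebras II: outer automorphisms. arXiv preprint (2023).

\bibitem[CL]{CL} {\sc I. Chifan \& J. Lim}, Property (T) group factors whose Jones index set equals all positive integers. arXiv:2511.04822.

\bibitem[Co]{Co} {\sc A. Connes}, A factor of type II$_1$ with countable fundamental group. {\it J. Operator Theory} {\bf 4} (1980).

\bibitem[CJ]{CJ} {\sc A. Connes \& V.F.R. Jones}, Property T for von Neumann algebras. {\it Bull. London Math. Soc.} {\bf 17} (1985).

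\bibitem[DGO]{DGO} {\sc F. Dahmani, V. Guirardel \& D. Osin}, Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces. {\it Mem. Amer. Math. Soc.} {\bf 245} (2017).

\bibitem[Da]{Da} {\sc M.W. Davis}, {\it The geometry and topology of Coxeter groups.} Princeton University Press, 2008.

\bibitem[De]{De} {\sc S. Deprez}, Type II$_1$ factors with arbitrary countable endomorphism group. arXiv:1301.2618.

\bibitem[DV]{DV} {\sc S. Deprez \& S. Vaes}, A classification of all finite index subfactors for a class of group-measure space II$_1$ factors. arXiv:1002.2129.

\bibitem[DJ]{DJ} {\sc J. Dymara \& T. Januszkiewicz}, Cohomology of buildings and their automorphism groups. {\it Invent. Math.} {\bf 150} (2002).

\bibitem[FR]{FR} {\sc S. Falgui\`eres \& S. Raum}, Tensor C$^*$-categories arising as bimodule categories of II$_1$ factors. {\it Adv. Math.} {\bf 237} (2013).

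\bibitem[FV]{FV} {\sc S. Falgui\`eres \& S. Vaes}, The representation category of any compact group is the bimodule category of a II$_1$ factor. {\it J. Reine Angew. Math.} {\bf 643} (2010).

\bibitem[GY]{GY} {\sc L. Giorgetti \& W. Yuan}, Realization of rigid C$^*$-tensor categories via Tomita bimodules. {\it J. Operator Theory} {\bf 81} (2019).

\bibitem[GM]{GM} {\sc M. Gromov \& V.D. Milman}, A topological application of the isoperimetric inequality. {\it Amer. J. Math.} {\bf 105} (1983).

\bibitem[HKL]{HKL} {\sc U. Haagerup, S. Knudby \& T. de Laat}, A complete characterization of connected Lie groups with the Approximation Property. {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 49} (2016).

\bibitem[IPP]{IPP} {\sc A. Ioana, J. Peterson \& S. Popa}, Amalgamated free products of weakly rigid factors and calculation of their symmetry groups. {\it Acta Math.} {\bf 200} (2008).

\bibitem[Oz]{Oz} {\sc N. Ozawa}, Weak amenability of hyperbolic groups. {\it Groups Geom. Dyn.} {\bf 2} (2008).

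\bibitem[P81]{P81} {\sc S. Popa}, On a problem of R.V. Kadison on maximal abelian $^*$-subalgebras in factors. {\it Invent. Math.} {\bf 65} (1981).

\bibitem[P95]{P95} {\sc S. Popa}, An axiomatization of the lattice of higher relative commutants of a subfactor. {\it Invent. Math.} {\bf 120} (1995).

\bibitem[P06]{P06} {\sc S. Popa}, Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups, I. {\it Invent. Math.} {\bf 165} (2006).

\bibitem[P21]{P21} {\sc S. Popa}, Coarse decomposition of II$_1$ factors. {\it Duke Math. J.} {\bf 170} (2021).

\bibitem[PS]{PS} {\sc S. Popa \& D. Shlyakhtenko}, Universal properties of $L(\F_\infty)$ in subfactor theory. {\it Acta Math.} {\bf 191} (2003).

\bibitem[PV]{PV} {\sc S. Popa \& S. Vaes}, W$^*$-rigidity paradigms for embeddings of II$_1$ factors. {\it Comm. Math. Phys.} {\bf 395} (2022).

\bibitem[dlS]{dlS} {\sc M. de la Salle}, Strong property (T) for higher rank lattices. {\it Acta Math.} {\bf 223} (2019).

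\bibitem[Sh]{Sh} {\sc Y. Shalom}, Bounded generation and Kazhdan's property (T). {\it Publ. Math. IH\'ES} {\bf 90} (1999).

\bibitem[Su]{Su} {\sc Y. Suzuki}, Examples of property (T) II$_1$ factors with nontrivial fundamental groups. arXiv:2612.11177.

\bibitem[V1]{V1} {\sc S. Vaes}, Factors of type II$_1$ without non-trivial finite index subfactors. {\it Trans. Amer. Math. Soc.} {\bf 361} (2009).

\bibitem[V2]{V2} {\sc S. Vaes}, Explicit computations of all finite index bimodules for a family of II$_1$ factors. {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 41} (2008).

\bibitem[VPH]{VPH} {\sc P. Vop\v{e}nka, A. Pultr \& Z. Hedrl\'{\i}n}, A rigid relation exists on any set. {\it Comment. Math. Univ. Carolinae} {\bf 6} (1965).

\bibitem[Ya]{Ya} {\sc S. Yamagami}, C$^*$-tensor categories and free product bimodules. {\it J. Funct. Anal.} {\bf 197} (2003).

\end{thebibliography}

\end{document}
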